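\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\boole}[1]{\mathbf{1}\{#1\}}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newenvironment{proof}{\begin{trivlist}\item[]\textbf{Proof:}}{$\Box$\end{trivlist}}

\begin{document}

\title{Can a Finite Vocabulary Attain the Least Entropy?\\
Facts and Words for Tilings and Amenable Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A shift of finite type is a set of infinite texts specified by a finite
vocabulary. Over an amenable group, every nonempty shift of finite type
contains such shifts of arbitrarily small entropy, and every sofic shift is
covered by such shifts with an arbitrarily small excess of entropy. We show
that neither limit need be attained. First, for each $d\ge 2$, we construct a
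nonempty $\Z^d$ shift of finite type all of whose nonempty subshifts of finite
type have positive entropy. This answers a question of Barbieri for lattices;
the earlier examples lived on locally finite groups. Second, we determine the
finitely generated amenable groups over which every sofic shift has a cover of
finite type with the same entropy. They are exactly the virtually cyclic
groups. In both constructions we plant independent
binary facts in a text and weigh them against its vocabulary. The second result
rests on a bound resembling D\k{e}bowski's theorem about facts and words, with the rank of a
matrix in place of mutual information.
\end{abstract}

\section{Introduction}

The simplest way to describe a set of infinite texts is to list the words of
some fixed shape that may appear in them. A set described in this way is called
a shift of finite type (SFT). If we allow hidden annotations of letters, which
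are erased afterwards, we obtain a sofic shift, and the annotated SFT is called
its cover. These are the combinatorial counterparts of Markov and hidden Markov
processes. They make sense for texts written on a line, on a lattice $\Z^d$, or
on any group.

Two approximation theorems say that a large vocabulary removes almost all
superfluous entropy. Every nonempty SFT contains nonempty SFTs of arbitrarily
small entropy, and every sofic shift has covers of entropy arbitrarily close to
its own. For lattices these results go back to Quas and Trow \cite{QT} and
Desai \cite{Desai}. For countable amenable groups, see Barbieri
\cite{Barbieri} and Bland, McGoff, and Pavlov \cite{BMP}. Our subject is the
following question:
\begin{quote}
  Can a single finite vocabulary remove all of the superfluous entropy?
\end{quote}
On the line it can. A nonempty SFT over $\Z$ contains a periodic orbit, and a
sofic shift over $\Z$ has a cover of equal entropy \cite{LM}.

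Beyond the line, the question splits into two known problems. Barbieri
\cite{Barbieri} asked whether an SFT over an amenable group can fail to contain
an SFT of zero entropy. Raymond \cite{Raymond} gave examples over infinite
locally finite groups. To our knowledge, there has been no example over $\Z^2$
or over any other infinite finitely generated amenable group. The problem of
covers of equal entropy was posed for lattices by Weiss, cf.\
\cite{Boyle,HM}, and it arises in the same form over every amenable group. The
best published general result is the approximation theorem of \cite{BMP}. A
variant of the problem, in which a countable shift is to have a countable
cover, was answered in the negative by T\"orm\"a \cite{Torma}.

Our arguments have a parallel in the paper of D\k{e}bowski \cite{Debowski} on stochastic
models of natural language. It studies texts that describe a pool of
independent binary facts in a consistent way, the model example being the Santa
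Fe process. Its theorem about facts and words is a chain of two inequalities.
The number of facts is bounded by the information shared across a cut of the
text. This information is bounded by the vocabulary of a universal code,
because such a code has no redundancy per symbol. Hence a source with many
facts escapes all Markov models.

A similar opposition of facts and words appears in our two results.
\begin{enumerate}
\item For each $d\ge2$, there is a nonempty SFT over $\Z^d$ which contains no
  nonempty SFT of zero entropy. In fact, a vocabulary of cubes of side $R$
  leaves entropy at least $R^{-d-o(1)}$ (Theorem \ref{theoZero}).
\item Over a finitely generated amenable group, all sofic shifts have covers of
  equal entropy if and only if the group is virtually cyclic (Theorem
  \ref{theoCovers}).
\end{enumerate}
The first result is proved by placing independent
facts at all scales, so that each finite vocabulary misses some of them. The
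second uses a chain of two inequalities resembling that of \cite{Debowski}. Lattices are its easiest
case. It holds equally for the lamplighter group, for the Grigorchuk group, and
for groups with an undecidable word problem, since the proof needs neither a
subgroup $\Z^2$ nor any embedded computation.

Several ingredients are borrowed. The first construction uses the
fixed-point tilings of Durand, Romashchenko, and Shen \cite{DRS}, together with
the diversification slots which Durand and Romashchenko \cite{DR} introduced to
build minimal SFTs. Large forced regions without entropy appear in \cite{BPS}.
The second construction uses the rank bound of communication complexity
\cite{MS}, applied to unambiguous picture languages in \cite{AGMR}, and product
weights as in the theory of fractional covers \cite{KKN}. The computation of
the rank on a lattice of partitions follows \cite{DW,HMT}. Communication
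complexity has been proposed as an obstacle to soficity \cite{GJ}, and shifts
defined by connected components have recently been shown to be nonsofic
\cite{GM}. In contrast, our shift is sofic, and the obstacle concerns only the
entropy of its covers.

The paper proceeds as follows. Section \ref{secShifts} fixes the notation. In
Section \ref{secZero}, we obtain the SFT without subshifts of finite type of
zero entropy. Section \ref{secSantaFe} introduces the Santa Fe shift over a
group, and Section \ref{secFactsWords} states its theorem about facts and
words. In Section \ref{secCovers}, we derive the classification of groups.
Section \ref{secConclusion} concludes. The two halves of the theorem about
facts and words are proved in Appendices \ref{secFactsRank} and
\ref{secRankWords}. The tiles for Section \ref{secZero} are built in Appendix
\ref{secTiles}.

\section{Shifts and vocabularies}
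\label{secShifts}

Let $G$ be a finitely generated amenable group and let $S$ be a finite
symmetric generating set which contains the identity $e$. Paths and connected
sets refer to the Cayley graph, whose edges join $g$ with $gs$ for
$s\in S\setminus\{e\}$. We write $|F|$ for the cardinality of $F$. By
amenability, there are nonempty finite sets $F_n$ with
$|F_nS\setminus F_n|/|F_n|\to0$. We will twice use the following packing
property.
\begin{itemize}
\item[(P)] For each nonempty finite $K\subset G$ there is $\delta>0$ such that,
  for large $n$, the set $F_n$ contains at least $\delta|F_n|$ disjoint
  translates $gK$.
\end{itemize}
Indeed, for large $n$ at least half of the elements $g\in F_n$ satisfy
$gK\subset F_n$, and each choice of $g$ excludes at most $|K|^2$ of them.

A \emph{text} over a finite alphabet $\B$ is a map $x:G\to\B$. The group acts
on texts by $(gx)(g')=x(g^{-1}g')$. A \emph{shift} is a closed invariant set
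$X\subset\B^G$. Its \emph{vocabulary} of a finite shape $F$ and, for nonempty
$X$, its \emph{entropy} are
\begin{align}
  V(F|X):=\{x|_F:x\in X\},\qquad
  h(X):=\lim_{n\to\infty}\frac{\log|V(F_n|X)|}{|F_n|}.
\end{align}
The limit exists and does not depend on the choice of the sets $F_n$.

\begin{definition}
  A shift $X$ is an \emph{SFT of range} $r\ge1$ if it contains every text $x$
  such that $(gx)|_{S^r}\in V(S^r|X)$ for all $g\in G$. A \emph{cover} of a
  shift $Y$ is an SFT $X$ with a continuous equivariant surjection
  $\pi:X\to Y$. A shift which has a cover is called \emph{sofic}.
\end{definition}
For $G=\Z^d$, we speak of an SFT of \emph{order} $R$ if the same condition
holds with the cube $[0,R)^d$ in place of $S^r$. Every cover satisfies
$h(X)\ge h(Y)$. After the usual recoding of blocks as letters, which preserves
entropy, we may assume that $\pi$ acts letter by letter. We always do so.

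For a finite set $E$, put $\partial_rE:=ES^{2r}\setminus E$. Any translate
$gS^r$ which meets $E$ lies in $E\cup\partial_rE$. Hence an SFT $X$ of range
$r$ has the gluing property:
\begin{itemize}
\item[(G)] If $x,x'\in X$ agree on $\partial_rE$, then the text equal to $x'$
  on $E$ and to $x$ elsewhere belongs to $X$.
\end{itemize}

For comparison, we record the approximation theorems. Our proofs do not depend
on them.
\begin{theorem}[cf.\ \cite{Desai,Barbieri,BMP}]
  \label{theoApprox}
  Let $\epsilon>0$. Every nonempty SFT contains a nonempty SFT of entropy less
  than $\epsilon$. Every nonempty sofic shift $Y$ has a cover of entropy less
  than $h(Y)+\epsilon$.
\end{theorem}

\section{Facts which no vocabulary can fix}
\label{secZero}

In this section $G=\Z^d$ with $d\ge2$. It is easy to build a hierarchical SFT
with free binary facts at every scale. This is not enough, since a smaller
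vocabulary may forbid one of the two values at all scales at once. We will
therefore force each text to contain large regions without free facts, in which
all short words needed to state the facts of higher scales occur anyway.

A \emph{tile} is a unit cube with colored faces. An arrangement of tiles is
\emph{valid} if adjacent faces have equal colors. A valid arrangement on $\Z^d$
is a \emph{tiling}. A \emph{block} is a cube of side $2$. The following theorem
is proved in Appendix \ref{secTiles}.

\begin{theorem}[hierarchy of tiles]
  \label{theoTiles}
  Let $N_k:=4^k$. For some $k_0$ and all $k\ge k_0$, there exist
  \begin{itemize}
  \item finite sets of tiles $\tau_k$ with surjective maps $p:\tau_k\to\{0,1\}$,
    called flags,
  \item nonempty sets $W_k\subset[0,N_k)^d$ with
    $\alpha:=\prod_{k\ge k_0}(1-|W_k|/N_k^d)>0$,
  \item injective maps $\sigma_k$ which assign a valid cube of side $N_k$, made
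    of tiles from $\tau_k$, to each pair $(t,z)\in\tau_{k+1}\times\{0,1\}$ with
    $z\le p(t)$,
  \end{itemize}
  such that the following conditions hold.
  \begin{itemize}
  \item[(a)] Cubes $\sigma_k(t,z)$ and $\sigma_k(t',z')$ match along a face if
    and only if $t$ and $t'$ do. Every tiling by $\tau_k$ is a translate of a
    grid of such cubes.
  \item[(b)] In $\sigma_k(t,z)$, the tiles on $W_k$ have flag $0$ and all other
    tiles have flag $z$.
  \item[(c)] If a block of tiles with flag $0$ occurs in some tiling by
    $\tau_k$, then it occurs in every cube $\sigma_k(t,0)$.
  \end{itemize}
\end{theorem}

A \emph{text of level} $k$ is a tiling by $\tau_k$ in which each tile $t$
carries a bit $z\le p(t)$, called its \emph{fact}. Thus the fact is free where
the flag is $1$ and vanishes elsewhere. To \emph{expand} a text of level $k+1$,
we replace each pair $(t,z)$ by $\sigma_k(t,z)$ and give the new tiles any
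permitted facts. Finite valid arrangements are expanded in the same way. By
(a), each text of level $k$ is a translate of an expansion. By (b), a tile with
fact $0$ expands only to tiles with flag $0$ and fact $0$, so all of its
iterated expansions are unique.

\begin{theorem}[zero entropy is not attained]
  \label{theoZero}
  For each $d\ge2$, there are a nonempty SFT $X$ over $\Z^d$ and a constant $c$
  such that every nonempty SFT $X'\subset X$ of order $R\ge2$ satisfies
  \begin{align}
    \label{ZeroBound}
    h(X')\ge R^{-d}\exp\left(-c\sqrt{\log R}\right)>0.
  \end{align}
\end{theorem}
\begin{proof}
  Let $X$ be the set of texts of level $k_0$, which is an SFT. A tile of level
  $k$ expands to a cube of level $k_0$ with side $L_k:=N_{k_0}\cdots N_{k-1}$,
  where $L_{k_0}=1$.

  First, for each $K\ge k_0$ there is a text of level $K$ with fact $1$ at the
  origin. To see this, take a tile of level $K'>K$ with flag and fact $1$.
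  Expand it down to level $K$, always setting the facts equal to the flags. By
  (b), at least a fraction $\alpha$ of the resulting tiles have fact $1$. Hence
  one of them lies at a distance from the boundary which tends to infinity with
  $K'$, and the claim follows by compactness. In particular, $X$ is nonempty.

  Now let $X'$ be as in the statement, and let $j$ be the least index with
  $L_j\ge R$. Pick $x\in X'$. Up to a translation, $x$ is an iterated expansion
  of a text of level $j+2$. Since $W_{j+1}$ is nonempty, the intermediate text
  of level $j+1$ has a tile with flag $0$, and thus with fact $0$. By (c), the
  intermediate text of level $j$ contains every block with flags $0$ that
  occurs in any tiling by $\tau_j$. Such a block has a unique iterated
  expansion. Moreover, every cube of side $R$ lies within the expansion of some
  block of level $j$. Therefore, if a text of level $j$ has all flags $0$, each
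  cube of side $R$ in its expansion to level $k_0$ occurs in $x$. Since $X'$
  has order $R$, this expansion belongs to $X'$. By (b), we conclude that
  \begin{align}
    \label{Invisible}
    \text{each text of level $j+1$ with all facts $0$ expands to a member of $X'$.}
  \end{align}

  Take $K>j+2$ and a text of level $K$ with fact $1$ at the origin. Expand it
  down to level $j+2$, setting the facts equal to the flags. The tile at the
  origin yields at least $\alpha(L_K/L_{j+2})^d$ tiles with flag $1$. Reset
  their facts arbitrarily, expand once more, and put all facts of level $j+1$
  equal to $0$. By (\ref{Invisible}), each choice leads to a member of $X'$.
  Since the maps $\sigma_k$ are injective, distinct choices lead to distinct
  words on $[0,L_K)^d$. Letting $K\to\infty$, we obtain
  \begin{align}
    h(X')\ge \alpha L_{j+2}^{-d}\log 2.
  \end{align}
  Finally, we have $L_{j+2}=64^jL_{j-1}<64^jR$, whereas
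  $R>L_{j-1}=2^{j^2-O(j)}$ gives $j=O(\sqrt{\log R})$. This yields
  (\ref{ZeroBound}).
\end{proof}

\section{The Santa Fe shift}
\label{secSantaFe}

We return to a general group $G$. In the Santa Fe process \cite{Debowski}, each
letter is a statement about a hidden binary variable, and no two statements
contradict each other. To obtain a finite alphabet, we will let a letter speak
only about nearby variables, but we will also let it say that two variables are
equal.

Attach two binary variables $Z_{g,1}$ and $Z_{g,2}$ to each $g\in G$. Let $\A$
be the finite alphabet whose letters are all sets of formal equations $u=v$,
where
\begin{align}
  u,v\in(S\times\{1,2\})\cup\{0,1\}.
\end{align}
A letter written at $g$ asserts its equations, with each symbol $(s,i)$ read as
$Z_{gs,i}$. The empty set of equations is called the \emph{blank}.

\begin{definition}
  The \emph{Santa Fe shift} $Y_G\subset\A^G$ consists of the texts whose
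  equations have a common solution $Z\in\{0,1\}^{G\times\{1,2\}}$.
\end{definition}

The pairs $(y,Z)$ such that $Z$ solves the equations of $y$ form an SFT, so
$Y_G$ is sofic. This cover wastes entropy on variables which the text leaves
undetermined. We will show that all other covers waste entropy too, unless $G$
is virtually cyclic.

Call a pattern on a subset of $G$ \emph{consistent} if its equations have a
common solution. We note two properties.
\begin{itemize}
\item[(Y1)] Every restriction of a consistent pattern is consistent.
\item[(Y2)] If $y$ is blank on $DS^2\setminus D$, then $y\in Y_G$ if and only
  if $y|_D$ and $y|_{G\setminus D}$ are both consistent.
\end{itemize}
Property (Y2) holds since letters on $D$ mention only variables attached to
$DS$, whereas letters outside $DS^2$ mention none of them. In particular, any
two consistent patterns at a distance greater than $2$ occur together in a
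text. That is, $Y_G$ is strongly irreducible.

\section{Theorem about facts and words}
\label{secFactsWords}

We will compare three numbers associated with a finite set $E\subset G$. The
first counts what can be said inside $E$ about variables that are accessible
from far away. A \emph{ray} is a one-way infinite path without repeated
vertices.

\begin{definition}
  A \emph{switchboard} in $E$ consists of pairwise disjoint rays
  $R_1,\ldots,R_p$ and pairwise disjoint connected sets
  $B_1,\ldots,B_q\subset E$, called \emph{buses}. An \emph{assignment} is a map
  $f:\{1,\ldots,p\}\to\{1,\ldots,q\}$ such that $R_i$ meets $B_{f(i)}$ for all
  $i$. The fibers of $f$ partition the set of rays. We denote by $U(E)$ the
  largest number of distinct partitions obtained from a single switchboard in
  $E$.
\end{definition}
Each ray will carry one variable, and rays assigned to the same bus will carry
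equal variables. Thus $E$ can hold about $\log_2U(E)$ independent binary facts
about which variables are equal.

The second number takes the role of mutual information.
\begin{definition}
  For a finite $D\supset E$, consider the real matrix
  \begin{align}
    M_D(a,b):=\boole{\text{the pattern $ab$ on $D$ is consistent}},
    \qquad a\in\A^E,\ b\in\A^{D\setminus E}.
  \end{align}
  We denote by $\rho(E)$ the largest rank of $M_D$ over all such $D$.
\end{definition}

The third number is the size of the vocabulary which a cover uses around $E$.
Recall that $G$ is \emph{one-ended} if the complement of each finite set has
exactly one infinite connected component.

\begin{theorem}[facts and words]
  \label{theoFactsWords}
  Let $G$ be one-ended, and let $X$ be a cover of $Y_G$ of range $r$ with
  $h(X)=h(Y_G)$. Then for every finite $E\subset G$ we have
  \begin{align}
    U(E)\le\rho(E)\le|V(\partial_rE|X)|.
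  \end{align}
\end{theorem}
\begin{proof}
  The left inequality is Theorem \ref{theoFactsRank} in Appendix
  \ref{secFactsRank}. The right one is Theorem \ref{theoRankWords} in Appendix
  \ref{secRankWords}.
\end{proof}

The assumption $h(X)=h(Y_G)$ corresponds to the universality of the code in
\cite{Debowski}. There is one difference of scale. Here the number of facts is
bounded by the logarithm of the number of words, because a cover passes a
single word across the cut.

\section{Covers of equal entropy}
\label{secCovers}

It remains to find sets which hold many more facts than they have boundary
points. In $\Z^2$ we may take a rectangle with $2\ell$ rows and $\ell$ columns.
The rows, extended to the right, are the rays and the columns are the buses.
This gives $U(E)\ge\ell^\ell$ with a boundary of size $O(\ell)$. A general
group has no rectangles, and we will find $E$ by an extremal argument.

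We use three known results.
\begin{itemize}
\item A finitely generated amenable group which is not virtually cyclic is
  one-ended. Indeed, an infinite finitely generated group has one, two, or
  infinitely many ends. It is virtually cyclic in the second case and contains
  a nonabelian free group in the third \cite{Stallings}.
\item A connected, locally finite, vertex-transitive graph with one end
  contains arbitrarily many pairwise disjoint rays
  \cite[Proposition 5.6]{Thomassen}.
\item For a finite set $T$, let $\kappa(T)$ be the largest number of disjoint
  rays starting in $T$. Then $\kappa(T)$ is also the least size of a set which
  meets all rays starting in $T$. This is Menger's theorem, applied to $T$ and
  a large sphere and followed by compactness.
\end{itemize}

A \emph{shell} of a nonempty finite set $K$ is a finite connected set, disjoint
from $K$, which meets every ray starting in $K$.
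\begin{theorem}
  \label{theoShells}
  If $G$ is one-ended, then every nonempty finite set $K$ has arbitrarily many
  pairwise disjoint shells.
\end{theorem}
\begin{proof}
  The set $G\setminus K$ has finitely many components. Let $\Omega$ be the
  infinite one. Finitely many vertices of $\Omega$ are adjacent to $K$. Joining
  them by paths in $\Omega$, we obtain a finite connected set $\Sigma$. A ray
  starting in $K$ enters $\Omega$, and its first vertex in $\Omega$ is adjacent
  to $K$. Hence $\Sigma$ is a shell. Now repeat with $K\cup\Sigma$ in place of
  $K$.
\end{proof}

\begin{theorem}[many facts behind a small boundary]
  \label{theoManyFacts}
  Suppose that $G$ is not virtually cyclic. For every integer $\ell\ge2$, there
  is a nonempty finite set $E$ such that
  \begin{align}
    \label{ManyFacts}
    \log U(E)\ge\frac{\log\ell}{4}\,|ES\setminus E|.
  \end{align}
\end{theorem}
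\begin{proof}
  Choose $8\ell$ disjoint rays and let $T$ be the set of their starting points.
  Choose $9\ell$ disjoint shells of $T$. Cut each ray down to a finite initial
  segment which meets all of these shells. Let $H$ be the union of the segments
  and the shells. A translate $gH$, with its translated segments and shells,
  will be called a \emph{hub}, and $gT$ will be called its \emph{core}. For a
  finite family $I$ of disjoint hubs, let $\kappa(I)$ be the value of $\kappa$
  on the union of their cores.

  By (P), the set $F_n$ contains a family of at least $\delta|F_n|$ disjoint
  hubs. All rays starting in their cores meet $F_nS\setminus F_n$. Hence, by
  amenability, there is a nonempty finite family $I$ of disjoint hubs such that
  \begin{align}
    \label{Deficient}
    \kappa(I)<2\ell|I|.
  \end{align}
  Choose such a family minimal under inclusion. Since $\kappa(I)\ge8\ell$, we
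  have $|I|>4$. Let $C$ be a set of size $\kappa(I)$ which meets all rays
  starting in the cores of $I$. Let $E$ be the union of those components of
  $G\setminus C$ which meet these cores. Each such component is finite, as
  otherwise it would contain a ray starting in a core. Thus $E$ is finite and
  $ES\setminus E\subset C$.

  Call a hub \emph{good} if it contains fewer than $8\ell$ points of $C$. By
  (\ref{Deficient}), more than $3|I|/4$ hubs of $I$ are good. Let $J$ consist
  of $\lceil|I|/2\rceil$ good hubs. This is a nonempty proper subfamily of $I$,
  so minimality gives
  \begin{align}
    \label{Sufficient}
    \kappa(J)\ge2\ell|J|.
  \end{align}
  In a good hub, one of the $8\ell$ segments avoids $C$ and therefore lies in
  $E$. At least $\ell$ of the shells avoid $C$ as well. They are connected and
  meet that segment, so they also lie in $E$. We choose $\ell$ such shells in
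  each hub of $J$ as the buses.

  By (\ref{Sufficient}), there are $2\ell|J|$ disjoint rays starting in the
  cores of $J$. Together with the buses they form a switchboard in $E$. Suppose
  that $p_i$ of these rays start in the $i$-th hub. Each of them meets all
  $\ell$ buses of that hub. Assign the first $\min(p_i,\ell)$ of them to
  distinct buses of the hub in a fixed way, and assign the remaining ones to
  arbitrary buses of the hub. Distinct choices give distinct partitions. Hence
  \begin{align}
    U(E)\ge\prod_{i\in J}\ell^{\,p_i-\ell}=\ell^{\,\ell|J|}.
  \end{align}
  Since $|ES\setminus E|\le|C|<2\ell|I|\le4\ell|J|$, we obtain
  (\ref{ManyFacts}).
\end{proof}

We can now classify the groups. The positive half is a routine transfer of the
classical result for $\Z$.

\begin{theorem}[covers of equal entropy]
  \label{theoCovers}
  Let $G$ be a finitely generated amenable group. If $G$ is virtually cyclic,
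  then every nonempty sofic shift over $G$ has a cover of equal entropy.
  Otherwise, every cover $X$ of the sofic shift $Y_G$ satisfies $h(X)>h(Y_G)$.
\end{theorem}
\begin{proof}
  Suppose that $G$ is not virtually cyclic and that $X\subset\B^G$ is a cover
  of $Y_G$ of range $r$ with $h(X)=h(Y_G)$. We have
  $\partial_rE\subset(ES\setminus E)S^{2r}$. Thus, for the sets $E$ of Theorem
  \ref{theoManyFacts}, Theorem \ref{theoFactsWords} gives
  \begin{align}
    \frac{\log\ell}{4}\,|ES\setminus E|
    \le\log|V(\partial_rE|X)|
    \le|ES\setminus E|\,|S|^{2r}\log|\B|.
  \end{align}
  The set $ES\setminus E$ is nonempty, so this fails for large $\ell$.

  Now let $G$ be virtually cyclic. Over a finite group every shift is an SFT.
  So assume that $G$ has an infinite cyclic normal subgroup $\langle t\rangle$
  with a finite transversal $T\ni e$. Let $Y$ be a nonempty sofic shift over an
  alphabet $\A_0$. Rewrite $y\in Y$ as the sequence $\hat y$ with
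  $\hat y_n:=(y(t^nu))_{u\in T}$. This rewriting turns SFTs over $G$ into SFTs
  over $\Z$, so the sequences $\hat y$ form a sofic shift over $\Z$. It has a
  right-resolving presentation \cite[Section 3.3]{LM}. This is a cover
  $X_0\subset\B^{\Z}$, given by a map $\lambda:\B\to\A_0^T$, in which each word
  is determined by its first letter and its image.

  Let $X$ consist of those $x\in\B^G$ which satisfy
  \begin{align}
    (x(gt^n))_{n\in\Z}\in X_0,\qquad
    \lambda(x(g))_u=\lambda(x(gu))_e
  \end{align}
  for all $g\in G$ and $u\in T$. This is an SFT. Put
  $\pi(x)(g):=\lambda(x(g))_e$. The rewriting of $\pi(x)$ is
  $(\lambda(x(t^n)))_{n\in\Z}$, so $\pi(x)\in Y$. Conversely, given $y\in Y$,
  for each $u\in T$ choose $(x(ut^n))_{n\in\Z}\in X_0$ lying over the rewriting
  of $u^{-1}y$. Then $\lambda(x(g))_v=y(gv)$ for all $g\in G$ and $v\in T$.
  Hence $x\in X$ and $\pi(x)=y$, so $X$ is a cover.

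  Finally, take $F_n:=\{ut^i:u\in T,\ |i|\le n\}$. The word $x|_{F_n}$ is
  determined by the letters $x(ut^{-n})$ for $u\in T$ and by $\pi(x)|_{F_nT}$.
  Since $|F_nT\setminus F_n|$ is bounded, we obtain $h(X)\le h(Y)$.
\end{proof}

\section{Conclusion}
\label{secConclusion}

We have shown that both parts of Theorem \ref{theoApprox} are only
approximations. Over $\Z^d$ with $d\ge2$, an SFT can force its texts to list in
advance all short words in which facts of larger scales are stated. Then no
finite vocabulary removes these facts, and every nonempty subshift of finite
type has positive entropy. Over each finitely generated amenable group which is
not virtually cyclic, a consistent system of equations can hold more facts
inside a set than a cover without redundancy can handle on its boundary. Then
no cover has the same entropy as the shift.

Two questions remain outside the reach of these arguments. The shift $Y_G$ has
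positive entropy, and we do not know whether a sofic shift of zero entropy over
$\Z^2$ must have a cover of zero entropy. Nor do we know for which finitely
generated amenable groups an analogue of Theorem \ref{theoZero} holds.

\appendix

\section{Facts and rank}
\label{secFactsRank}

Let $\Pi$ be the set of those partitions of $\{\xi_1,\ldots,\xi_p,0,1\}$ in
which $0$ and $1$ lie in different parts. We write $P\le T$ if $P$ refines $T$,
and $P\vee Q$ for the finest partition which is coarser than both $P$ and $Q$.
Read a partition as the system of equations which identifies the symbols within
each part. Then $P$ and $Q$ have a common binary solution if and only if
$P\vee Q\in\Pi$. The next statement is proved by the factorization method of
\cite{DW}.

\begin{theorem}
  \label{theoPartitions}
  The matrix $K(P,Q):=\boole{P\vee Q\in\Pi}$, where $P,Q\in\Pi$, is
  nonsingular.
\end{theorem}
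\begin{proof}
  Let $\nu(T)$ be the number of parts of $T$ which contain neither $0$ nor $1$.
  Fix $P\in\Pi$ and an integer $q\ge2$. Count the maps from
  $\{\xi_1,\ldots,\xi_p,0,1\}$ to $\{0,\ldots,q-1\}$ which fix $0$ and $1$ and
  are constant on the parts of $P$. Grouping these maps by their partitions
  into fibers, we obtain
  \begin{align}
    q^{\nu(P)}=\sum_{T\in\Pi:\,P\le T}\ \prod_{i=1}^{\nu(T)}(q-1-i).
  \end{align}
  Both sides are polynomials in $q$, so the equality also holds for $q=1$.
  Hence
  \begin{align}
    \label{Factorization}
    K(P,Q)=\sum_{T\in\Pi}\boole{P\le T}\,(-1)^{\nu(T)}\nu(T)!\,\boole{Q\le T}.
  \end{align}
  Indeed, for $P\vee Q\in\Pi$ this is the previous equality applied to
  $P\vee Q$, and otherwise all terms vanish. The matrix $\boole{P\le T}$ is
  triangular with a unit diagonal in any linear extension of the order. Thus
  (\ref{Factorization}) writes $K$ as a product of three nonsingular matrices.
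\end{proof}

\begin{theorem}[facts and rank]
  \label{theoFactsRank}
  If $G$ is one-ended, then $U(E)\le\rho(E)$ for every finite $E\subset G$.
\end{theorem}
\begin{proof}
  The blank pattern is consistent, so $\rho(E)\ge1$. Consider a switchboard in
  $E$ with $p\ge1$ rays which admits an assignment. By Theorem
  \ref{theoShells}, there are disjoint shells $\Sigma_1,\ldots,\Sigma_p$ of
  $E$. Each ray meets $E$ and hence meets all of these shells. Cut each ray
  down to a finite initial segment which contains all of its points in $E$ and
  in the shells. Let $D$ be the union of $E$, the shells, and the segments.

  We first write some fixed equations. For consecutive vertices $g,g'$ of a
  segment, we write $Z_{g,1}=Z_{g',1}$ at $g$. For adjacent vertices $g,g'$ of
  the same bus or of the same shell $\Sigma_j$, we write $Z_{g,2}=Z_{g',2}$ at
  $g$. The segments are pairwise disjoint, and so are the buses and the shells.
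  Hence these equations say precisely that the $i$-th segment carries one
  variable $\xi_i$, and that each bus and each shell carries one further
  variable.

  For an assignment $f$ and each $i$, we add $Z_{g,1}=Z_{g,2}$ at one point
  $g\in R_i\cap B_{f(i)}$. These points lie in $E$. Let $a_f\in\A^E$ be the
  resulting pattern on $E$, including the fixed equations written there. Let
  $P_f\in\Pi$ be the partition of the variables $\xi_i$ given by $f$, with $0$
  and $1$ as singletons.

  For $Q\in\Pi$, we reserve a separate shell for each part of $Q$ which
  contains some $\xi_i$. For each $\xi_i$ in this part, we add
  $Z_{g,1}=Z_{g,2}$ at one point $g$ where $R_i$ meets the reserved shell. If
  the part contains a constant $c\in\{0,1\}$, we also add $Z_{g,1}=c$ there.
  These points lie outside $E$. Let $b_Q\in\A^{D\setminus E}$ be the resulting
  pattern, again including the fixed equations.

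  The pattern $a_fb_Q$ is consistent exactly when $P_f$ and $Q$ have a common
  solution. Thus $M_D(a_f,b_Q)=K(P_f,Q)$. By Theorem \ref{theoPartitions}, the
  rows of $K$ are linearly independent. Hence the rank of $M_D$ is at least the
  number of distinct partitions $P_f$.
\end{proof}

\section{Rank and words}
\label{secRankWords}

If the rank exceeds the number of boundary words, we will construct a weight on
visible patterns whose average equals one over the cover but is exponentially
large over the shift.

\begin{theorem}[rank and words]
  \label{theoRankWords}
  Let $X$ be a cover of $Y_G$ of range $r$. If $\rho(E)>|V(\partial_rE|X)|$ for
  some finite $E\subset G$, then $h(X)>h(Y_G)$.
\end{theorem}
\begin{proof}
  Write $Y:=Y_G$. For $w\in V(\partial_rE|X)$, put
  \begin{align}
    A_w:=\{\pi(x)|_E:x\in X,\ x|_{\partial_rE}=w\}\subset\A^E.
  \end{align}
  Choose $D$ such that $M_D$ has rank $\rho(E)$. Some column $M_D(\cdot,b)$ is
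  not a linear combination of the indicators of the sets $A_w$. This column is
  the indicator of a nonempty set $C\subset\A^E$. Project it onto the
  orthogonal complement of those indicators and rescale. We obtain a function
  $\phi:\A^E\to[-1,1]$ and a number $\epsilon>0$ such that
  \begin{align}
    \label{Phi}
    \sum_{a\in A_w}\phi(a)=0\ \text{ for all $w$},\qquad
    \sum_{a\in C}\phi(a)=\epsilon|C|.
  \end{align}

  Put $D':=DS^{2r}$. This set contains both $DS^2$ and $\partial_rE$. Extend
  $b$ by blanks to a pattern $b'$ on $D'\setminus E$. Say that a text $y$ is
  \emph{open} at $g$ if $(g^{-1}y)|_{D'\setminus E}=b'$. We identify patterns on
  translates of a set with patterns on that set. By (Y1) and (Y2), if $y\in Y$
  is open at $g$, then overwriting $gE$ with $a$ gives a member of $Y$ exactly
  when $a\in C$.

  Let $F:=F_n$ for a large $n$. By (P), there are disjoint sets
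  $g_1D',\ldots,g_mD'\subset F$ with $m\ge\delta|F|$. For $v\in V(F|Y)$, let
  $J(v)$ be the set of indices $i$ such that $v$ is open at $g_i$, and let
  $a_i(v)$ be the pattern of $v$ on $g_iE$. Define the weight
  \begin{align}
    \Lambda(v):=\prod_{i\in J(v)}\bigl(1+\phi(a_i(v))\bigr)\ge0.
  \end{align}

  First we sum the weight over the cover. Put
  $O:=F\setminus\bigcup_ig_iE$ and
  \begin{align}
    \mathcal{P}:=\{(x|_O,\pi(x)|_F):x\in X\}.
  \end{align}
  Clearly $|\mathcal{P}|\le|V(F|X)|$. Fix the first coordinate $u$ of a pair
  $(u,v)\in\mathcal{P}$. It determines $v|_O$, the set $J(v)$, and the words
  $w_i$ on the sets $g_i\partial_rE$. By (G), the tuple $(a_i(v))_{i=1}^m$
  ranges over the whole product $A_{w_1}\times\cdots\times A_{w_m}$. By
  (\ref{Phi}), the average of $\Lambda$ over this product equals one. Since
  $\Lambda\ge0$ and each $v\in V(F|Y)$ appears in some pair, we obtain
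  \begin{align}
    \label{SumCover}
    |V(F|X)|\ge|\mathcal{P}|=\sum_{(u,v)\in\mathcal{P}}\Lambda(v)
    \ge\sum_{v\in V(F|Y)}\Lambda(v).
  \end{align}

  Next we sum the weight over the shift. Fix $v|_O$, which determines
  $J=J(v)$, and fix $a_i(v)$ for $i\notin J$. Then $(a_i(v))_{i\in J}$ ranges
  over the whole product $C^J$. Thus (\ref{Phi}) gives
  \begin{align}
    \label{SumShift}
    \sum_{v\in V(F|Y)}\Lambda(v)=\sum_{v\in V(F|Y)}(1+\epsilon)^{|J(v)|}.
  \end{align}

  It remains to see that $J(v)$ is large on average. Fix $a\in C$ and an index
  $i$. By (Y1) and (Y2), overwriting $g_iD'$ with $ab'$ maps $V(F|Y)$ into
  itself. Each word in the image is open at $g_i$ and has at most $|\A|^{|D'|}$
  preimages. Hence at least a fraction $\gamma:=|\A|^{-|D'|}$ of all words is
  open at $g_i$, and the average of $|J(v)|$ is at least $\gamma m$. By
  (\ref{SumCover}), (\ref{SumShift}), and Jensen's inequality,
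  \begin{align}
    |V(F|X)|\ge|V(F|Y)|\,(1+\epsilon)^{\gamma\delta|F|}.
  \end{align}
  The numbers $\gamma$, $\delta$, and $\epsilon$ do not depend on $n$. Therefore
  $h(X)\ge h(Y)+\gamma\delta\log(1+\epsilon)$.
\end{proof}

\section{Construction of the hierarchy of tiles}
\label{secTiles}

Here we prove Theorem \ref{theoTiles}. The fixed point and the slots are ideas
from \cite{DRS} and \cite{DR}, respectively. Since we need exact control of all
fillings, we carry out the construction in full.

We first define a tile set $\tau_k[\mu]$ for any transition table $\mu$ of a
deterministic one-tape Turing machine which takes input on a fixed number of
tracks. The table will be chosen later. Put $n:=2^k$ and $N:=4^k$. If $k$ is
too small for the layout below to fit, then $\tau_k[\mu]$ is declared empty.

\paragraph{Ordinary tiles.}
A \emph{position} is an element of $(\Z/N\Z)^d$, identified with $[0,N)^d$. We
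view positions as unit cubes filling a torus. The faces which separate a
coordinate $N-1$ from a coordinate $0$ form the \emph{border}. A color is a
triple consisting of a \emph{label}, a bit, and a \emph{signal}. The label is a
face of the torus. The signal belongs to a finite set $\mathcal{S}$, described
below, which contains a blank and does not depend on $k$.

For $0\le i,j<n$, the position $(2i,2j,0,\ldots,0)$ is called the \emph{gate}
$(i,j)$. A \emph{wire} is a line of positions parallel to an axis which passes
through a gate. A position which is not a gate lies on at most one wire. An
\emph{ordinary tile} with position $u$ and flag $p\in\{0,1\}$ is any tile
satisfying the following rules.
\begin{itemize}
\item Its labels are the corresponding faces of $u$.
\item Its bits equal $0$ on border faces and $p$ on all other faces.
\item If $u$ lies on no wire, then all signals are blank.
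\item If $u$ lies on a wire but is not a gate, then the two signals along the
  wire are equal and the others are blank.
\item If $u$ is a gate, then its signals obey the rules of the next paragraph.
\end{itemize}

\paragraph{Gates.}
Consecutive gates in $[0,N)^d$ are joined by wires, so they form an
$n\times n$ array. We call these connections \emph{links} and the remaining
faces of gates \emph{terminals}. Encode the colors for parameter $k+1$ by
binary strings of a fixed length $m=O(k+\log|\mathcal{S}|)$, by listing their
fields. A signal has a data part and a machine part.

The data parts hold $2d$ strings $c^{\pm1},\ldots,c^{\pm d}\in\{0,1\}^m$. For
each $0\le i<m$, we require the following.
\begin{itemize}
\item All vertical links in column $i$ carry the tuple of the $i$-th bits of
  all $2d$ strings. The bottom and top terminals of this column carry
  $c^{-2}_i$ and $c^{+2}_i$.
\item In row $i$, the links and the terminal to the left of gate $(i,i)$ carry
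  $c^{-1}_i$. Those to the right of it carry $c^{+1}_i$.
\item For $a\ge3$, the two terminals of gate $(i,i)$ in direction $a$ carry
  $c^{-a}_i$ and $c^{+a}_i$.
\end{itemize}
All other data parts are blank.

The machine parts are blank on terminals. On the vertical links above row $j$,
where $0\le j\le n-2$, they spell the first $n$ tape cells of machine $\mu$
after $j$ steps, with the state written in the scanned cell. A halted
configuration stays unchanged. This is enforced as follows.
\begin{itemize}
\item Row $0$ writes the initial configuration. Its tracks contain the table
  $\mu$, the number $k+1$ in unary, the flag of gate $(0,0)$, and the $2d$
  strings.
\item In rows $1,\ldots,n-2$, each horizontal link repeats the two cells which
  enter its two gates from below. Thus a gate sees three consecutive cells and
  applies $\mu$. A missing neighbor counts as an empty cell. The horizontal
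  links of the other two rows have blank machine parts.
\item Row $n-1$ forbids any state other than the accepting one.
\end{itemize}
Each of these requirements amounts to conditions on the signals and the flag of
single gates. The set $\mathcal{S}$ consists of all pairs of a data part and a
machine part of the kinds just mentioned. Given the flag and the $2d$ strings,
all signals of the array are determined.

We will need the following observation.
\begin{itemize}
\item[(D)] A valid block of ordinary tiles with positions $u+\{0,1\}^d$ is
  determined by its outer colors.
\end{itemize}
Indeed, no two gates are adjacent. So each inner face belongs to a tile which
is not a gate, and its signal is either blank or a copy of the signal on the
opposite, outer face. As for the flags, the border cuts the block into boxes.
The flag is constant on each box, and each box has an outer face off the
border, where the flag can be read.

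\paragraph{Slots.}
Call a block of positions $u+\{0,1\}^d$ \emph{active} if
$u_a\in\{-1,0,\ldots,2n-1\}$ modulo $N$ for some direction $a$. A block which
is not active lies within $[2n,N)^d$ and meets no wire. An \emph{entry}
consists of a direction $a$, a corner $u$ with $u_a$ in the above range, and a
signal for each face of each position in the block. An entry is \emph{correct}
if it defines a valid block of ordinary tiles with flag $0$. Correct entries
exist: take blank signals on an active block without gates. For fixed $\mu$,
there are $O(nN^{d-1})$ entries. We number them lexicographically.

Divide the central cube $[N/4,3N/4)^d$ into $(N/8)^d$ cubes of side $4$, also
numbered lexicographically. For large $k$, they outnumber the entries and are
disjoint from all active blocks. For each correct entry, consider the cube with
the same number. We call its central block a \emph{slot} and the rest of it a
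\emph{frame}. Let $W_k$ be the union of the slots. Then $W_k$ is nonempty and
\begin{align}
  \label{SlotDensity}
  |W_k|/N^d=O(2^{-k}).
\end{align}

The set $\tau_k[\mu]$ is obtained from the set of ordinary tiles by two
changes. We delete all tiles with positions in $W_k$. In each tile whose
position is adjacent to a slot, we replace the color facing the slot by the
corresponding outer color of the entry. We call such a face \emph{forged}.

A tile has at most one forged face, and the label of any other face determines
its position. It follows that the colors of a tile determine its position and
its flag. Also, a face between two positions of a frame never serves as a
forged label, since frames are disjoint from active blocks.

\paragraph{The fixed point.}
Consider the following problem. Given $\mu$, a number $k$ in unary, a bit $z$,
and $2d$ binary strings, decide whether the strings encode the colors of a tile
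in $\tau_k[\mu]$ with flag at least $z$. This can be done in polynomial time.
Recognizing the type of a position, decoding an entry from its number, and
checking the rules for a bounded number of ordinary tiles require only
arithmetic on $O(k+\log|\mathcal{S}|)$-bit numbers and inspection of the table
$\mu$. In particular, the machine $\mu$ is never run.

From now on, let $\mu$ be the table of a one-tape machine which solves this
problem in polynomial time and never moves left of its initial cell. Put
$\tau_k:=\tau_k[\mu]$. On the inputs written by the gates, this machine halts
in time polynomial in $k$. Hence there is $k_0$ such that for all $k\ge k_0$
the layout fits and the machine halts within $n-2$ steps.

Consequently, the valid arrays of gates with a common flag $z$ correspond
bijectively to the tiles $t\in\tau_{k+1}$ with $p(t)\ge z$, and their terminals
spell the colors of $t$. Complete such an array to a cube of side $N$ by giving
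flag $z$ to all positions outside $W_k$, continuing the signals along the
wires, and filling each slot with its entry. The result is a valid cube, which
we call $\sigma_k(t,z)$.

Its outer colors depend only on the colors of $t$, face by face, and determine
them. Thus $\sigma_k$ is injective and the first sentence of (a) holds.
Condition (b) holds by construction. Tiles with both flags exist. Finally,
$\alpha>0$ by (\ref{SlotDensity}), since each factor is positive. It remains to
prove the second sentence of (a) and condition (c).

\paragraph{Every tiling is a grid.}
Consider a tiling by $\tau_k$, and suppose that some site carries a tile whose
position lies in a frame. Labels of faces between positions of a frame are
never forged, and a frame is connected since $d\ge2$. Hence the whole frame
appears around this site, in its proper arrangement. We call the $2^d$ sites
which it surrounds \emph{enclosed}.

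An enclosed site has $d\ge2$ faces whose labels are prescribed by the frame. At
least one of them is not forged in the tile at this site. So this tile has the
position prescribed by the entry, and it is ordinary. By (D), the enclosed
block equals the entry. In particular, a site which carries a frame tile is
never enclosed.

A forged face always looks at an enclosed site. Hence two adjacent sites which
are not enclosed carry consecutive positions. The sites which are not enclosed
form a connected set, because any path can be diverted along the frames. After
a translation, each such site $v$ therefore has position $v$ modulo $N$. Since
no tile has a position in $W_k$, the enclosed sites are exactly those in
$W_k+N\Z^d$.

Within a cube of the resulting grid, the sites outside the slots are connected
through faces which are neither forged nor on the border. So they have a common
flag $z$. The gates of this cube form a valid array, which determines all
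signals on its wires. Thus the cube equals $\sigma_k(t,z)$ for some $t$. This
proves (a).

\paragraph{Every block is listed.}
Take a block of tiles with flag $0$ in a tiling, and consider its sites modulo
$N$ relative to the grid. If they form an active block, then the tiles define a
correct entry. This entry occurs in a slot of every cube $\sigma_k(t,0)$.

Otherwise, the block lies in the part $[2n,N)^d$ of a single cube
$\sigma_k(t',z)$. This part meets no wire, so it depends only on $z$. If $z=0$,
then the block occurs at the same place in every $\sigma_k(t,0)$. If $z=1$,
then all of its sites lie in $W_k$. Since distinct slots are separated by
frames, the block is a slot, and again it occurs in every $\sigma_k(t,0)$. This
proves (c) and completes the proof of Theorem \ref{theoTiles}. $\Box$

\end{document}
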